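# The singularity conjecture in rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the hitting measure of a finitely supported admissible random walk on a cocompact lattice in any rank one symmetric space is singular with respect to Lebesgue measure. With known results for the other discrete groups, this proves the Kaimanovich–Le Prince singularity conjecture for admissible walks in rank one. In real hyperbolic space the proof is a determinant estimate based on loop-erased walks. In the complex, quaternionic and octonionic cases, we show that absolute continuity contradicts the invariance of von Neumann rank under finite-dimensional twists.

## 1. Introduction

Let $X$ be a real, complex or quaternionic hyperbolic space, or the octonionic hyperbolic plane. Let $\Gamma<\operatorname{Isom}(X)$ be discrete and non-elementary. A probability measure $\mu$ on $\Gamma$ is *admissible* if its support generates $\Gamma$ as a semigroup. The associated random walk converges almost surely to $\partial X$, and the law $\nu$ of its limit is the *hitting measure*.

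The singularity conjecture of Kaimanovich and Le Prince [KL] predicts that $\nu$ is singular with respect to Lebesgue measure when $\mu$ has finite support. Finite support cannot be dropped [Fu], and neither can discreteness [BPS, Bou].

### Previous results

For lattices with cusps, singularity goes back to Guivarc'h and Le Jan [GL]. Gadre, Maher and Tiozzo [GMT] derived it from the superlinear growth of word length along Lebesgue-typical geodesics. Gadre [Ga] then found the precise $T\log T$ law for the cusp excursions behind this growth. Gekhtman and Tiozzo [GT] proved singularity for all non-uniform rank one lattices; see also [RT]. Kim and Zimmer [KZ] proved it for Zariski-dense groups of infinite covolume.

A cocompact lattice has no cusp excursions, and this case resisted much longer. For $X=\mathbb H^2$ it was settled in 2026 by Bénard [Be] and, independently, by Kosenko and Tiozzo [KT]. Bogachev [Bog] extended [KT] to cocompact real hyperbolic lattices containing a convex cocompact codimension-one subgroup. This covers all cocompact lattices in dimension three and all cubulated ones. Such subgroups are not known to exist for general real hyperbolic lattices. They cannot exist in quaternionic or octonionic lattices, which have property (T).

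### New results

**Theorem 1.1.** *Let $X$ be a rank one symmetric space of noncompact type and let $\Gamma<\operatorname{Isom}(X)$ be a cocompact lattice. The hitting measure of every finitely supported admissible probability measure on $\Gamma$ is singular with respect to Lebesgue measure.*

The measure need not be symmetric, and $\Gamma$ may have torsion. Combining the theorem with [GT, Corollary 4.2] and [KZ, Theorem 1.5] gives the following.

**Corollary 1.2.** *The same conclusion holds for every Zariski-dense discrete subgroup of $\operatorname{Isom}(X)^0$.*

Let $h(\mu)$ be the asymptotic entropy, $\ell(\mu)$ the drift in $X$, and $Q$ the volume entropy of $X$. By [GT], equality in Guivarc'h's inequality $h(\mu)\le Q\ell(\mu)$ forces $\nu$ to be equivalent to Lebesgue measure. The dimension of $\nu$ in the visual metric is $h(\mu)/\ell(\mu)$ [Ta]. Hence:

**Corollary 1.3.** *In the setting of Theorem 1.1, $h(\mu)<Q\ell(\mu)$. In the visual metric, the Hausdorff dimension of $\nu$ is strictly smaller than that of $\partial X$.*

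As in [KT] and [Bog], we assume admissibility. In dimension two, [Be] needs only that the support generates $\Gamma$ as a group. We make no claim in higher rank.

### The method

If $\nu$ is not singular, the Naïm kernel of the walk equals the Liouville kernel up to normalization. This is also the starting point of [KT] and [Bog]. In real hyperbolic space we show that large minors of the first kernel are smaller than those of the second (Section 3).

For the other spaces we construct a finite-dimensional representation $(\tau,V)$ and an equivariant transform $J$ from smooth densities on $\partial X$ to $\ell^2(\Gamma;V)$ (Section 4). If the density $\rho$ of $\nu$ were smooth, $J\rho$ would be a nonzero square-summable solution of the $\tau$-twisted harmonic equation. For finitely supported $\mu$, a theorem of Boschheidgen and Jaikin-Zapirain [BJ] rules out such solutions.

However, $\rho$ is only known to be Hölder. Sections 5 and 6 overcome this by reducing the problem to finite von Neumann dimension and continuing analytically in a damping parameter.

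Twisting by characters appears in [Be], and von Neumann dimension appears in [Bog]. Both are used differently here.

## 2. Preliminaries

Throughout, $\Gamma$ and $\mu$ are as in Theorem 1.1. Implied constants may depend on $X$, $\Gamma$ and $\mu$.

### 2.1. Geometry

Normalize the maximal sectional curvature to be $-1$. Then $Q=n-1,\ 2n,\ 4n+2,\ 22$ for $\mathbb H^n_{\mathbb R},\ \mathbb H^n_{\mathbb C},\ \mathbb H^n_{\mathbb H},\ \mathbb H^2_{\mathbb O}$ respectively, where $n\ge2$.

Fix $o\in X$ and identify $B=\partial X$ with the unit sphere of $T_oX$. Write $d\eta$ for its round probability measure and $|\xi-\eta|$ for Euclidean distance. All Hölder spaces refer to Euclidean distance. Let $(\cdot|\cdot)$ be the Gromov product at $o$. The visual metric $d_B(\xi,\eta)=e^{-(\xi|\eta)}$ is smooth off the diagonal.

For an isometry $g$, put $|g|=\operatorname{dist}(o,go)$ and let $\hat g\in B$ be the direction of $go$, chosen arbitrarily if $go=o$. In Gromov products we write $g$ for $go$. For a function $f$ on $B$, put $\tilde f(g)=f(\hat g)$. Set
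$$P_g(\eta)=e^{2(g|\eta)-|g|},\qquad \pi(g)f=P_g^Q\cdot(f\circ g^{-1}).$$
The function $P_g$ is smooth, and $g_*(f\,d\eta)=(\pi(g)f)\,d\eta$.

We use the following standard estimates. A $d_B$-ball of radius $r\le1$ has measure $\asymp r^Q$, and
$$|\xi-\eta|\lesssim d_B(\xi,\eta)\lesssim|\xi-\eta|^{1/2},\tag{2.1}$$
$$P_g(\eta)\asymp\frac{e^{-|g|}}{(e^{-|g|}+d_B(\eta,\hat g))^2},\tag{2.2}$$
$$|\hat x-\widehat{xz}|\lesssim_z e^{-|x|},\tag{2.3}$$
$$\#\{y\in\Gamma:\ l\le|y|<l+1,\ (y|x)\ge m\}\lesssim e^{Q(l-m)}\qquad(x\in\Gamma\cup B).\tag{2.4}$$
In horospherical coordinates, a translation of length $t$ acts with eigenvalues $e^{-t}$ and, in the non-real cases, $e^{-2t}$. So the Cartan decomposition gives
$$d_B(g\eta,\hat g)\le Ce^{-|g|}\quad\Longrightarrow\quad\|dg_\eta\|\lesssim_C e^{-|g|}.\tag{2.5}$$

For fixed $y$ we also have
$$|y^{-1}x|=|x|-\log P_y(\hat x)+O_y(e^{-|x|}),\qquad \big|\widehat{y^{-1}x}-y^{-1}\hat x\big|\lesssim_y e^{-3|x|/2}.\tag{2.6}$$
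Indeed, the rays from $o$ and from $yo$ through $xo$ meet there at an angle $O_y(e^{-|x|})$. Comparison with $\mathbb H^2$ gives the first estimate. By (2.1), the endpoints of these rays have visual distance $O_y(e^{-|x|/2})$ as seen from $xo$. Moving the base point to $o$ multiplies this by $O_y(e^{-|x|})$, which gives the second.

Finally, (2.4) and Schur's test with the function $e^{-Q|x|/2}$ show that
$$\text{convolution by }e^{-(Q/2+t)|x|}\text{ is bounded on }\ell^2(\Gamma)\text{ for every }t>0.\tag{2.7}$$

### 2.2. The Green function

Replacing $\mu$ by $(\delta_e+\mu)/2$ does not change $\nu$. By Kesten's theorem we may therefore assume that convolution by $\mu$ has norm less than $1$ on $\ell^2(\Gamma)$. Put
$$D=\delta_e-\mu,\qquad G=\sum_{k\ge0}\mu^{*k},\qquad G(x,y)=G(x^{-1}y).$$
Convolution by $G$ is the bounded inverse of convolution by $D$.

We recall the boundary theory of Ancona, which does not require symmetry; see [Go, Theorem 1.2 and §4.2], [BHM] and [GT]. First, $G(x,z)\asymp G(x,y)G(y,z)$ when $yo$ is within bounded distance of $[xo,zo]$. Second, there is $\alpha_0\in(0,1)$ such that
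$$\left|\frac{G(x,y)G(x',y')}{G(x,y')G(x',y)}-1\right|\lesssim e^{-\alpha_0r}\tag{2.8}$$
whenever $r$ is large and the segments $[xo,x'o]$ and $[yo,y'o]$ are at distance at least $r$.

Consequently $K(y,x)=G(y,x)/G(e,x)$ extends continuously to $x\in B$, where it equals $d(y_*\nu)/d\nu$. The limits
$$\check K_\xi(x)=\lim_{y\to\xi}\frac{G(y,x)}{G(y,e)},\qquad \Theta(\xi,\eta)=\lim_{x\to\xi,\ y\to\eta}\frac{G(x,y)}{G(x,e)G(e,y)}\quad(\xi\ne\eta)$$
exist. The *Naïm kernel* $\Theta$ is positive and locally Hölder of exponent
$$\alpha:=\alpha_0/2<1/2.$$

Let $\check\nu$ be the hitting measure of the reflected walk. The measure $\Theta\,d\check\nu\,d\nu$ is $\Gamma$-invariant. For a large fixed $C$, the $d_B$-ball with centre $\hat x$ and radius $Ce^{-|x|}$ has $\nu$-measure $\asymp G(x)$ and $\check\nu$-measure $\asymp G(x^{-1})$. This is the shadow lemma.

**From now on we assume, for a contradiction, that $\nu$ is not singular.** The following consequence is essentially known [BHM, GT, KT].

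**Proposition 2.1.** *We have $G(x)\asymp e^{-Q|x|}$. The measures $\nu$ and $\check\nu$ have positive densities $\rho,\check\rho\in C^\alpha(B)$, and for some $c>0$,*
$$\check\rho(\xi)\,\Theta(\xi,\eta)\,\rho(\eta)=c\,d_B(\xi,\eta)^{-2Q}.\tag{2.9}$$

*Proof.* Put $G_0(x)=e^{Q|x|}G(x)$. By the shadow lemma and Lebesgue differentiation, there is a set of $\eta$ of positive measure for which
$$G_0(x)\asymp \frac{d\nu}{d\eta}(\eta)\in(0,\infty)$$
for all sufficiently distant $x$ within a fixed distance of the ray $[o,\eta)$.

By ergodicity of the geodesic flow, we may choose such an $\eta$ whose ray is dense in $\Gamma\backslash T^1X$. Given $z\in\Gamma$, there are then arbitrarily distant $x$ such that the ray passes within a fixed distance of $xo$ and then of $xzo$. Ancona's inequality gives $G_0(xz)\asymp G_0(x)G_0(z)$. Hence $G_0(z)\asymp1$.

The shadow lemma now shows that $\nu$ and $\check\nu$ have densities bounded above and below. The Liouville current $d_B^{-2Q}\,d\xi\,d\eta$ is $\Gamma$-invariant and ergodic, so (2.9) holds almost everywhere. Fixing one variable at typical points shows that both densities have positive $C^\alpha$ versions. Then (2.9) holds everywhere off the diagonal. ∎

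## 3. Real hyperbolic space

Let $X=\mathbb H_{\mathbb R}^{Q+1}$, so that $d_B(\xi,\eta)=|\xi-\eta|/2$. For $u,v\in\mathbb R^Q$ of norm at most $1/2$, put
$$\xi(u)=\frac{(2u,|u|^2-1)}{1+|u|^2},\qquad \eta(v)=\frac{(2v,1-|v|^2)}{1+|v|^2}.$$
These parametrize disjoint closed caps $B_-$ and $B_+$. Let $m$ be a large integer and put $N=m^Q$. The next two lemmas contradict each other, which proves Theorem 1.1 in this case.

**Lemma 3.1.** *There is $c>0$ such that, for all large $m$ and all $\xi_1,\dots,\xi_N\in B_-$ and $\eta_1,\dots,\eta_N\in B_+$,*
$$|\det\Theta(\xi_i,\eta_j)|\le\exp(-c\,m^{Q+1+1/Q}).$$

*Proof.* Choose a smooth function $\chi$ on $B$ equal to $0$ near $B_-$ and to $1$ near $B_+$. Let
$$\Sigma=\{x\in\Gamma:\ \tilde\chi(xz)\ne\tilde\chi(x)\text{ for some }z\in\operatorname{supp}\mu\}.$$
This set does not accumulate on $B_-\cup B_+$.

*One path spends little time in $\Sigma$.* The weight of a finite path is the product of its transition probabilities. Dividing by $G(x,y)$ gives a probability measure $\mathbb P_{x,y}$ on paths from $x$ to $y$. Let $n(\omega)$ be the number of visits of $\omega$ to $\Sigma$.

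For $x$ close to $B_-$, $y$ close to $B_+$, and $z,z'\in\Sigma$, Proposition 2.1 gives
$$\frac{G(x,z)G(z',y)}{G(x,y)}\lesssim e^{-Q|z|}e^{-Q|z'|}.$$
Therefore
$$\mathbb P_{x,y}(n(\omega)>t)\lesssim\sum_{k\ge t}\sum_{z,z'}e^{-Q|z|}\mu^{*k}(z^{-1}z')e^{-Q|z'|}\lesssim\|\mu\|_{\ell^2\to\ell^2}^{\,t}$$
for integers $t\ge0$. Thus $\mathbb E_{x,y}e^{c_1n(\omega)}\le C$ for some $c_1>0$, uniformly in such $x$ and $y$.

*Many disjoint paths spend much time in $\Sigma$.* Consider $N$ vertex-disjoint self-avoiding paths of positive weight from $\{\tilde\chi=0\}$ to $\{\tilde\chi=1\}$. Let $\Sigma'$ be the set of their vertices in $\Sigma$. Summing the increments of $\tilde\chi$ and using (2.3) and (2.4), we get, for $k\ge2$,
$$N\lesssim\sum_{x\in\Sigma'}e^{-|x|}\lesssim k^{Q-1}\log k+\frac{\#\Sigma'}{k}.$$
Here we split the sum at $|x|=\log k$. Take $k=m^{1+1/Q}$. The first term on the right is $o(N)$, so $\#\Sigma'\gtrsim m^{Q+1+1/Q}$.

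*The determinant.* Fomin's identity [Fo, Theorem 6.1] states that
$$\det G(x_i,y_j)=\sum_{\sigma\in S_N}\operatorname{sgn}(\sigma)\sum_{(\omega_i)}\prod_i\operatorname{weight}(\omega_i).$$
The inner sum is over paths $\omega_i$ from $x_i$ to $y_{\sigma(i)}$ such that $\omega_j$ avoids the loop-erasure of $\omega_i$ whenever $i<j$. All sums converge absolutely.

Take $x_i$ close to $\xi_i$ and $y_j$ close to $\eta_j$. The loop-erasures in each term are disjoint, so $\sum_i n(\omega_i)\gtrsim m^{Q+1+1/Q}$. Markov's inequality for $N$ independent paths gives
$$\left|\det\frac{G(x_i,y_j)}{G(x_i,e)G(e,y_j)}\right|\le N!\,C^N\exp(-c_2m^{Q+1+1/Q}).$$
Let $x_i\to\xi_i$ and $y_j\to\eta_j$. The factor $N!\,C^N$ is absorbed for large $m$. ∎

**Lemma 3.2.** *There are $\xi_i\in B_-$ and $\eta_j\in B_+$ with*
$$|\det\Theta(\xi_i,\eta_j)|\ge\exp(-Cm^{Q+1}\log m).$$

*Proof.* Put $p(u,v)=1-2u\cdot v+|u|^2|v|^2$. Then
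$$d_B(\xi(u),\eta(v))^2=\frac{p(u,v)}{(1+|u|^2)(1+|v|^2)}.$$
By (2.9), it suffices to bound $\det p(u_i,u_j)^{-Q}$ from below for suitable points $u_i$.

Write $k\succeq k'$ if $k-k'$ is a positive semidefinite kernel. The expansion of the Poisson kernel in zonal harmonics [ABR, Chapter 5] reads
$$(1-|u|^2|v|^2)\,p(u,v)^{-Q/2}=\sum_kZ_k(u,v).$$
For $Q=1$ the right side is $1+uv$. Hence $p^{-Q/2}=\sum_lR_l$, where
$$R_l(u,v)=\sum_{2j+k=l}|u|^{2j}|v|^{2j}Z_k(u,v).$$
This is the reproducing kernel of the homogeneous polynomials of degree $l$, for the $L^2$ norm of the probability measure on $S^{Q-1}$.

The kernel $(u\cdot v)^l$ defines a positive operator of trace $1$ on that space, so $R_l\succeq(u\cdot v)^l$. Thus $p^{-Q/2}\succeq e^{u\cdot v}\succeq1$. The Schur product theorem gives $p^{-Q}\succeq e^{u\cdot v}$.

Let the $u_i$ run over the grid $\{t_1,\dots,t_m\}^Q$, where $t_i=i/(2Qm)$. The matrix $(e^{u_i\cdot u_j})$ is the $Q$-th Kronecker power of $(e^{t_it_j})$. Keeping the first $m$ terms of the exponential series gives
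$$\det(e^{t_it_j})\ge\frac{\prod_{i<j}(t_j-t_i)^2}{\prod_{l<m}l!}\ge\exp(-Cm^2\log m).$$
Raising this to the power $Qm^{Q-1}$ proves the lemma. ∎

## 4. A twisted boundary transform

For the rest of the paper $X$ is complex, quaternionic or octonionic, and $q=Q/2$.

**Proposition 4.1.** *There are a finite-dimensional complex representation $(\tau,V)$ of $\operatorname{Isom}(X)$ and a nonzero smooth map $T:B\to V$ such that, with $T_g(\eta)=\tau(g)T(g^{-1}\eta)$:*

1. $\|\tau(g)\|\lesssim e^{(q+1)|g|}$;
2. $|T_g(\eta)|\lesssim P_g(\eta)^{q+1}$;
3. $\left|\int\varphi\,T_g\,d\eta\right|\lesssim e^{-(q+1/2)|g|}$ *when $\varphi$ is $1$ or a coordinate function on $B\subset T_oX$.*

In the complex case one can take $T(\zeta)=(\zeta,1)^{\otimes(n+1)}$ on the unit sphere of $\mathbb C^n$. We give a uniform proof.

*Proof.* Let $\mathbf G=\operatorname{Isom}(X)^0$, let $\mathbf K$ be the stabilizer of $o$, and let $\mathbf{MAN}$ be a minimal parabolic subgroup, fixing $\eta_0\in B$. Since $\mathbf K/\mathbf M=B$ is simply connected, $\mathbf M$ is connected. Let $H\in\mathfrak a$ generate the unit speed translation towards $\eta_0$. Its eigenvalues on $\mathfrak n$ are $1$ and $2$.

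Choose a Cartan subalgebra $\mathfrak t\oplus\mathfrak a$, with $\mathfrak t\subset\mathfrak m$, and positive roots compatible with $\mathfrak n$. Then $H$ is the coroot of a real root $\beta$. Let $W$ be the complex Weyl group and $\rho_{\mathfrak g}$ the half-sum of the positive roots, so that $\rho_{\mathfrak g}(H)=q$. In standard coordinates, define $\lambda$ by the following table.

| $X$ | type | $\beta$ | $\lambda$ | $\lambda+s_\beta\rho_{\mathfrak g}$ |
|---|---|---|---|---|
| $\mathbb H^n_{\mathbb C}$ | $A_n$ | $e_1-e_{n+1}$ | $(n,-1,\dots,-1)$ | $(\frac n2,\frac n2-2,\frac n2-3,\dots,-\frac n2,\frac n2-1)$ |
| $\mathbb H^n_{\mathbb H}$ | $C_{n+1}$ | $e_1+e_2$ | $(2n+1,1,0,\dots,0)$ | $(n+1,-n,n-1,\dots,1)$ |
| $\mathbb H^2_{\mathbb O}$ | $F_4$ | $e_1$ | $(6,3,1,1)$ | $\frac12(1,11,5,3)$ |

Here $\rho_{\mathfrak g}$ is $(\frac n2,\frac n2-1,\dots,-\frac n2)$, $(n+1,n,\dots,1)$ and $\frac12(11,5,3,1)$ respectively. In each case $\lambda$ is dominant, lies in the root lattice, and satisfies
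$$\lambda(H)=q+1,\qquad\lambda+s_\beta\rho_{\mathfrak g}\in W\rho_{\mathfrak g}.$$

Let $(\tau,V_0)$ be the representation of $\mathbf G$ with highest weight $\lambda$, with a $\mathbf K$-invariant norm. The Cartan decomposition gives (1). On the $\mathbf N$-fixed subspace $V_0^{\mathbf N}$, the element $H$ acts by $q+1$ and $\mathbf M$ acts by an irreducible representation $\sigma$.

Consider the smooth maps $T:B\to V_0$ with $T(k\eta_0)\in\tau(k)V_0^{\mathbf N}$ for all $k\in\mathbf K$. They satisfy $|T_g(\eta)|=P_g(\eta)^{q+1}|T(g^{-1}\eta)|$, which gives (2). Under $T\mapsto T_g$ they form the principal series $I(\sigma,1)$, where induction is normalized and the parameter is evaluated on $H$. Its infinitesimal character is $\lambda+s_\beta\rho_{\mathfrak g}$, which is that of the trivial representation. Since $s_\beta$ fixes $\mathfrak t$, it fixes $\sigma$. So the standard intertwining operator is a map
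$$\mathsf A:I(\sigma,1)\to I(\sigma,-1).$$

We claim that $\mathsf A$ is not injective on $\mathbf K$-finite vectors. The two sides have equal $\mathbf K$-multiplicities. Injectivity would therefore make $I(\sigma,1)$ isomorphic, as a $(\mathfrak g,\mathbf K)$-module, to its Hermitian dual $I(\sigma,-1)$.

By [BW, Theorem III.3.3], a principal series of $\mathbf G$ with trivial infinitesimal character has nonzero $(\mathfrak g,\mathbf K)$-cohomology in exactly two consecutive degrees $j,j+1$. (This uses that $\mathbf M$ is compact and connected and that $\dim\mathfrak a=1$.) Poincaré duality [BW, Chapter I] would then give $2j+1=\dim X$. But $\dim X$ is even, which proves the claim.

Choose a nonzero $\mathbf K$-finite $T\in\ker\mathsf A$. The coordinates of the integrals in (3) are $\mathbf K$-finite matrix coefficients of $\ker\mathsf A$. Collect these and their left and right $\mathbf K$-translates into a finite matrix, and let $\Psi(t)$ be its value at $\exp(tH)$. We use two classical facts.

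- By Langlands' lemma [Kn, Lemma 7.23], $e^{(q-1)t}\Psi(t)$ converges, and its limit is given by values of $\mathsf A$ on the translates of $T$. Thus $\Psi(t)=o(e^{(1-q)t})$.
- By the asymptotic expansion of matrix coefficients [Kn, Chapter VIII, §§7–8], if $\Psi\ne0$ then its leading term is a nonzero polynomial in $t$ times $e^{(c-q)t}$, where $c=(w\rho_{\mathfrak g})(H)$ for some $w\in W$.

Since $H$ is a coroot, $c$ is a nonzero integer. The first fact gives $c<1$, so $c\le-1$. This proves (3) for $g\in\mathbf G$.

Finally, let $V\supset V_0$ be the representation induced to $\operatorname{Isom}(X)$. Every isometry has the form $kg$, with $k$ fixing $o$ and $g\in\mathbf G$. Hence (1)–(3) persist. ∎

Let $\Gamma$ act on functions $u:\Gamma\to V$ by
$$(y\cdot u)(\gamma)=\tau(y)u(y^{-1}\gamma).$$

**Lemma 4.2.** *If $u\in\ell^2(\Gamma;V)$ and $u=\sum_y\mu(y)\,y\cdot u$, then $u=0$.*

*Proof.* Boschheidgen and Jaikin-Zapirain [BJ, Theorem 1.1] proved the following. If $\Gamma$ is sofic, $\tau$ is any finite-dimensional complex representation, and $a\in\mathbb C[\Gamma]$, then the von Neumann ranks satisfy
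$$\operatorname{rk}\Big(\sum_ya(y)\,\tau(y)\otimes y\Big)=\dim\tau\cdot\operatorname{rk}(a).$$
Our group is finitely generated and linear, hence residually finite, hence sofic. Since $\mu$ has finite support, $D\in\mathbb C[\Gamma]$. It is invertible on $\ell^2(\Gamma)$, so it has rank $1$. Its twist therefore has full rank and is injective. ∎

For $f\in C(B)$ define
$$Jf(\gamma)=\int_Bf\,T_\gamma\,d\eta.$$
A change of variables gives $J(\pi(y)f)=y\cdot Jf$.

**Lemma 4.3.** *For $\varphi\in C^2(B)$ and $f\in C^\alpha(B)$,*
$$|J\varphi(\gamma)|\lesssim\|\varphi\|_{C^2}\,e^{-(q+1/2)|\gamma|},\tag{4.1}$$
$$|Jf(\gamma)|\lesssim\|f\|_{C^\alpha}\,e^{-(q-1+\alpha)|\gamma|},\tag{4.2}$$
$$|J(\varphi f)(\gamma)-\varphi(\hat\gamma)Jf(\gamma)|\lesssim\|\varphi\|_{C^2}\|f\|_{C^\alpha}\,e^{-(q+\alpha)|\gamma|}.\tag{4.3}$$

*Proof.* By (2.1), (2.2) and Proposition 4.1(2),
$$\int|\eta-\hat\gamma|^t\,|T_\gamma(\eta)|\,d\eta\lesssim_t e^{-(q-1+t)|\gamma|}\qquad(0\le t<2).$$
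For (4.1), subtract the affine Taylor polynomial of $\varphi$ at $\hat\gamma$, and use Proposition 4.1(3) and $t=3/2$. For (4.2), subtract $f(\hat\gamma)$ and use $t=\alpha$. For (4.3), write
$$(\varphi-\varphi(\hat\gamma))f=f(\hat\gamma)(\varphi-\varphi(\hat\gamma))+O(|\eta-\hat\gamma|^{1+\alpha}),$$
and use (4.1) and $t=1+\alpha$. ∎

Fix $0<\varepsilon<\kappa<\alpha$, and put
$$\Omega=\{s\in\mathbb C:\ -\varepsilon/2<\operatorname{Re}s<2,\ |\operatorname{Im}s|<1\}.$$
Define the damped transform and its failure of equivariance by
$$J_sf(\gamma)=e^{-s|\gamma|}Jf(\gamma),\qquad c_y(s)f=J_s\big(P_y^s\,\pi(y)f\big)-y\cdot J_sf.$$
Then $c_y(0)=0$. With $f'=\pi(y)f$, we have
$$(c_y(s)f)(\gamma)=e^{-s|\gamma|}\Big[J(P_y^sf')(\gamma)-e^{-s(|y^{-1}\gamma|-|\gamma|)}Jf'(\gamma)\Big].$$
So (2.6), (4.2) and (4.3) give, uniformly for $s\in\Omega$,
$$|(c_y(s)f)(\gamma)|\lesssim_y\|f\|_{C^\alpha}\,e^{-(q+\alpha/2)|\gamma|}.\tag{4.4}$$
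Thus $c_y(s)f$ is square-summable throughout $\Omega$, even where $J_sf$ is not.

## 5. A Banach space of potentials

We now construct a space that parametrizes $\rho$, its translates, their products with smooth functions, and all smooth functions.

### 5.1. Traces

Let $\mathcal A_p$ be the space of functions $a$ on $\Gamma$ with
$$\|a\|_p=\sup_xe^{(Q+p)|x|}|a(x)|<\infty.$$
We say that $v:\Gamma\to\mathbb C$ has *trace* $f\in C^\alpha(B)$ if $v-G\tilde f/\tilde\rho\in\mathcal A_\alpha$. The trace is unique. Such a $v$ lies in $\ell^2(\Gamma)$, so $v=(v*D)*G$. For $\varphi\in C^2(B)$, the function $\tilde\varphi v$ has trace $\varphi f$.

**Lemma 5.1.** *If $a\in\mathcal A_1$, then $a*G$ has trace $\pi(a)\rho:=\sum_ya(y)\pi(y)\rho$. The $C^\alpha$ norm of the trace and the $\mathcal A_\alpha$ norm of the error are both $O(\|a\|_1)$.*

*Proof.* Assume $\|a\|_1\le1$, and put $b(x)=\sum_ya(y)K(y,x)$ for $x\in\Gamma\cup B$. This equals $(a*G)/G$ on $\Gamma$ and $\pi(a)\rho/\rho$ on $B$.

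Proposition 2.1 gives $K(y,x)\asymp e^{Q(2(y|x)-|y|)}$. By (2.4),
$$\sum_{y:\ m\le(y|x)<m+1}|a(y)|K(y,x)\lesssim\sum_{l\ge m}e^{Q(l-m)}e^{-(Q+1)l}e^{Q(2m-l)}\lesssim e^{-m}.$$

Let $r=(x|x')$. If $(y|x)\le r-C$, then (2.8) gives
$$K(y,x')=K(y,x)\big(1+O(e^{-\alpha_0(r-(y|x))})\big).$$
The remaining $y$ satisfy $(y|x),(y|x')\ge r-O(1)$, and contribute $O(e^{-r})$ to each of $b(x)$ and $b(x')$. Thus $b$ is bounded and $|b(x)-b(x')|\lesssim e^{-\alpha_0(x|x')}$. Apply this with $x'=\hat x$, and then with $x,x'\in B$. ∎

We regard a complex 1-form $Z$ on $B$ as a map to $T_oX\otimes\mathbb C$ that is tangent to $B$. Put $\pi(y)Z=P_y^Q\,(y^{-1})^*Z$, and define
$$E(Z)(x)=\frac1{\rho(\hat x)}\sum_z\mu(z)\,G(xz^{-1})\ Z(\hat x)\cdot\big(\hat x-\widehat{xz^{-1}}\big).$$
By (2.3), $\|E(Z)\|_1\lesssim\|Z\|_\infty$. Also $E(\varphi Z)=\tilde\varphi E(Z)$.

**Lemma 5.2.**

1. *If $v$ has trace $f$ and $\varphi\in C^2(B)$, then*
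$$(\tilde\varphi v)*D-\tilde\varphi\,(v*D)-E(f\,d\varphi)\in\mathcal A_{1+\alpha},$$
*with norm $\lesssim\|\varphi\|_{C^2}\big(\|f\|_{C^\alpha}+\|v-G\tilde f/\tilde\rho\|_\alpha\big)$.*
2. *For $y\in\Gamma$ and $Z\in C^\kappa$,*
$$\|\delta_y*E(Z)-E(\pi(y)Z)\|_{1+\kappa}\lesssim_y\|Z\|_{C^\kappa}.$$

*Proof.* (1) We have the exact identity
$$\big((\tilde\varphi v)*D-\tilde\varphi\,(v*D)\big)(x)=\sum_z\mu(z)\,v(xz^{-1})\big(\tilde\varphi(x)-\tilde\varphi(xz^{-1})\big).$$
Substitute
$$v(xz^{-1})=G(xz^{-1})\big((f/\rho)(\hat x)+O(e^{-\alpha|x|})\big),$$
$$\tilde\varphi(x)-\tilde\varphi(xz^{-1})=d\varphi(\hat x)\cdot\big(\hat x-\widehat{xz^{-1}}\big)+O(e^{-2|x|}).$$

(2) We have $(\delta_y*E(Z))(x)=E(Z)(y^{-1}x)$. Lemma 5.1 for $a=\delta_y$, together with (2.6), gives
$$\frac{G(y^{-1}xz^{-1})}{\rho(\widehat{y^{-1}x})}=\frac{G(xz^{-1})}{\rho(\hat x)}\big(P_y(\hat x)^Q+O_y(e^{-\alpha|x|})\big).$$
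By (2.3), (2.6) and $\kappa<1/2$,
$$Z(\widehat{y^{-1}x})\cdot\big(\widehat{y^{-1}x}-\widehat{y^{-1}xz^{-1}}\big)=((y^{-1})^*Z)(\hat x)\cdot\big(\hat x-\widehat{xz^{-1}}\big)+O_y\big(\|Z\|_{C^\kappa}e^{-(1+\kappa)|x|}\big).$$
Multiply these two estimates and sum against $\mu(z)$. ∎

The next lemma is where we use the smoothness of the Liouville kernel.

**Lemma 5.3.** *For every smooth function $f$ and every smooth 1-form $Z$ on $B$, there is $a\in\mathcal A_{1+\alpha}$ with $\pi(a+E(Z))\rho=f$.*

*Proof.* By (2.9), $\theta_\xi:=\rho\,\Theta(\xi,\cdot)$ is a constant multiple of $d_B(\xi,\cdot)^{-2Q}$. So it is smooth on $B\setminus\{\xi\}$.

For each $\eta$, the jets $(\theta_\xi(\eta),d\theta_\xi(\eta))$ with $\xi\ne\eta$ span $\mathbb R\oplus T^*_\eta B$. Otherwise there is a nonzero $Y\in T_\eta B$ such that $Y\log d_B(\xi,\cdot)$ is independent of $\xi$. Choose a one-parameter group $k_t\subset\mathbf K$ with velocity $Y$ at $\eta$, and take $\xi=k_{-t}\eta$. Then $\frac d{dt}\log d_B(\eta,k_t\eta)$ is constant for small $t>0$. This is impossible, since $d_B(\eta,k_t\eta)\to0$.

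A partition of unity now gives finitely many points $\xi_i$ and functions $\psi_i\in C_c^\infty(B\setminus\{\xi_i\})$ such that
$$\sum_i\psi_i\theta_{\xi_i}=f,\qquad\sum_i\psi_i\,d\theta_{\xi_i}=df-Z.$$
It follows that $\sum_i\theta_{\xi_i}\,d\psi_i=Z$.

We have $\check K_\xi*D=0$. By (2.8),
$$\check K_\xi(x)=G(x)\big((\theta_\xi/\rho)(\hat x)+O(e^{-\alpha|x|})\big),$$
uniformly for $\hat x$ in compact subsets of $B\setminus\{\xi\}$. Hence $v=\sum_i\tilde\psi_i\check K_{\xi_i}$ has trace $f$.

The computation in Lemma 5.2(1) is local, so it applies to each summand of $v$. It gives $v*D=a+E(Z)$ with $a\in\mathcal A_{1+\alpha}$. Since $v=(v*D)*G$, Lemma 5.1 finishes the proof. ∎

### 5.2. The space and its operators

Let $\mathcal A$ be the closure of the finitely supported functions in $\mathcal A_{1+\varepsilon}$. Let $\mathcal Z$ be the closure of the smooth 1-forms in $C^\kappa$. The inclusion of $\mathcal A_{1+\kappa}$ in $\mathcal A$ is compact, and so is the inclusion of $C^\alpha$ forms in $\mathcal Z$. Put
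$$\mathcal W=\mathcal A\oplus\mathcal Z,\qquad F(a,Z)=\pi(a+E(Z))\rho.$$
By Lemma 5.1, $F:\mathcal W\to C^\alpha(B)$ is bounded.

We lift multiplication and translation to $\mathcal W$. For $w=(a,Z)$, let $R_\varphi w$ be the remainder in Lemma 5.2(1) for $v=(a+E(Z))*G$. Let $R'_yZ=\delta_y*E(Z)-E(\pi(y)Z)$. Define bounded operators on $\mathcal W$ by
$$M_\varphi w=\big(\tilde\varphi a+R_\varphi w,\ \ \varphi Z+F(w)\,d\varphi\big),\qquad U_yw=\big(\delta_y*a+R'_yZ,\ \ \pi(y)Z\big).$$
The potential $(a'+E(Z'))*G$ of $(a',Z')=M_\varphi w$ is $\tilde\varphi v$, and that of $U_yw$ is $\delta_y*v$. Therefore
$$F(M_\varphi w)=\varphi F(w),\qquad F(U_yw)=\pi(y)F(w).\tag{5.1}$$
The map $\varphi\mapsto M_\varphi$ is linear and bounded on $C^2(B)$, and $M_1$ is the identity. The three correction terms $R_\varphi w$, $F(w)\,d\varphi$ and $R'_yZ$ are compact operators of $w$.

### 5.3. Rescaling

Let $R$ be large and let $S_R=\{y\in\Gamma:R\le|y|\le R+C_0\}$. By cocompactness, for suitable $C_0$ and $C$ independent of $R$, there is a smooth partition of unity $(\chi_y)_{y\in S_R}$ on $B$ with $\chi_y$ supported in $\{d_B(\cdot,\hat y)<Ce^{-R}\}$. Put
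$$A_y(s)=U_{y^{-1}}M_{\chi_yP_y^{-s}}.$$
This operator is holomorphic in $s$. By (5.1),
$$F(w)=\sum_{y\in S_R}P_y^s\,\pi(y)F(A_y(s)w).\tag{5.2}$$

The following is a quasi-compactness estimate of the kind familiar for transfer operators.

**Lemma 5.4.** *For each large $R$ there is a finite rank operator $\Pi$ on $\mathcal W$ such that*
$$\|(1-\Pi)A_y(s)\|\le Ce^{-(Q+1+\varepsilon/2)R}\qquad(y\in S_R,\ s\in\Omega),$$
*with $C$ independent of $R$.*

*Proof.* On $\mathcal A$, let $\Pi_n$ be restriction to $\{|x|\le n\}$. On $\mathcal Z$, let $\Pi_n$ average the rotations of a form against a nonnegative polynomial approximate identity on $SO(T_oX)$. These operators have finite rank and norm at most $1$, and they converge strongly to the identity.

Write $\varphi=\chi_yP_y^{-s}$. By (2.2), $P_y\asymp e^R$ on the support of $\varphi$, so $\|\varphi\|_\infty\lesssim e^{\varepsilon R/2}$. The operator $A_y(s)$ differs from
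$$(a,Z)\longmapsto\big(\delta_{y^{-1}}*(\tilde\varphi a),\ \pi(y^{-1})(\varphi Z)\big)\tag{5.3}$$
by a compact operator that depends continuously on $s\in\overline\Omega$. After composition with $1-\Pi_n$, this difference tends to zero in norm, uniformly in $s$. So it suffices to estimate (5.3).

The first component of (5.3) at $x$ is $\tilde\varphi(yx)a(yx)$. If it is nonzero and $|x|$ is large, then (2.6) gives $|yx|=|x|+R+O(1)$. Hence, for large $n$, the first component composed with $1-\Pi_n$ has norm $\lesssim e^{\varepsilon R/2}e^{-(Q+1+\varepsilon)R}$.

The second component has the form $Y=\mathsf m\cdot(Z\circ y)$, where $\mathsf m$ is a smooth matrix-valued function. Near the support of $\mathsf m$ we have $P_{y^{-1}}\asymp e^{-R}$ and, by (2.5), $\|dy\|\lesssim e^{-R}$. Thus $\|\mathsf m\|_\infty\lesssim e^{\varepsilon R/2}e^{-(Q+1)R}$. If $r_0>0$ is small enough in terms of $R$, then for $\|Z\|_{C^\kappa}\le1$,
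$$|Y(\eta)-Y(\eta')|\lesssim e^{\varepsilon R/2}e^{-(Q+1+\kappa)R}\,|\eta-\eta'|^\kappa\qquad(|\eta-\eta'|\le r_0).$$
The form $\Pi_nY$ is an average of rotations of $Y$, so it satisfies the same bound.

Moreover $\|(1-\Pi_n)Y\|_\infty\to0$ uniformly in $Z$ and $s$. This controls the supremum norm, and also the Hölder quotients at distances greater than $r_0$. Since $\kappa>\varepsilon$ and $S_R$ is finite, we may take $\Pi=\Pi_n$ with $n$ large. ∎

## 6. Analytic continuation and the end of the proof

In this section $\Gamma$ acts on $\ell^2(\Gamma)^N$ by right translations, and "equivariant" refers to this action. Write $\operatorname{tr}$ and $\dim_\Gamma$ for the von Neumann trace and dimension. We use the following standard properties [Lü, Chapter 1].

- A closed invariant subspace that maps boundedly and equivariantly onto $\ell^2(\Gamma)$ has dimension at least $1$.
- A proper closed invariant subspace of $\ell^2(\Gamma)$ has dimension less than $1$.
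- The dimension of a downward directed intersection of closed invariant subspaces of $\ell^2(\Gamma)^N$ is the infimum of their dimensions.

**Lemma 6.1.** *Let $\Xi_i(s):\ell^2(\Gamma)^N\to\ell^2(\Gamma)^{N_i}$ be any collection of holomorphic families of bounded equivariant operators on $\Omega$, with $N$ and each $N_i$ finite. If*
$$\dim_\Gamma\bigcap_i\ker\Xi_i(s)\ge1$$
*on a nonempty open subset of $\Omega$, then the same holds on all of $\Omega$.*

*Proof.* By the third property it suffices to treat finitely many families. Stacking them, we reduce to a single family $\Xi$. Put $k(s)=\dim_\Gamma\ker\Xi(s)$.

We use the subharmonicity of the logarithm of the Fuglede–Kadison determinant (compare [Br]). If $Y(s)$ is a holomorphic equivariant family and $H=Y^*Y$ is invertible, then
$$\partial\bar\partial\operatorname{tr}\log H=\operatorname{tr}\big(H^{-1}Y'^*(1-YH^{-1}Y^*)Y'\big)\ge0,$$
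because $YH^{-1}Y^*$ is an orthogonal projection.

Let $\Delta\subset\Omega$ be a closed disc with centre $s_0$. Let $g$ be holomorphic near $\Delta$, with $\operatorname{Re}g>0$. Taking $Y=(\Xi,e^{-tg})$ shows that
$$s\longmapsto\frac1{2t}\operatorname{tr}\log\big(\Xi(s)^*\Xi(s)+e^{-2t\operatorname{Re}g(s)}\big)$$
is subharmonic. By the spectral theorem, it converges pointwise and boundedly on $\Delta$ to $-k\operatorname{Re}g$ as $t\to\infty$. Hence
$$k(s_0)\operatorname{Re}g(s_0)\ \ge\ \text{the mean of }k\operatorname{Re}g\text{ over }\partial\Delta.$$

Let $O$ be the interior of $\{k\ge1\}$, and suppose that $\partial\Delta$ meets $O$. Choose $g$ so that $\operatorname{Re}g$ is a Poisson kernel of mean $1$ on $\partial\Delta$, and let it concentrate at a point of $O\cap\partial\Delta$. In the limit we obtain $k(s_0)\ge1$.

Every point sufficiently near a point of $\overline O\cap\Omega$ is the centre of such a disc. So $O$ is closed in $\Omega$, and therefore $O=\Omega$. ∎

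### Proof of Theorem 1.1 for the non-real spaces

**Step 1. Reduction to finite dimension.** Let
$$\mathcal Y=\ell^2\big(\Gamma;\operatorname{Hom}(\mathcal W,V)\big),$$
where $\operatorname{Hom}$ denotes bounded linear maps with the operator norm. For $\Phi\in\mathcal Y$ and $w\in\mathcal W$, write $\Phi[w]\in\ell^2(\Gamma;V)$ for the function $\gamma\mapsto\Phi(\gamma)w$.

With $\Pi$ as in Lemma 5.4, define
$$(L_1(s)\Phi)[w]=\sum_{y\in S_R}y\cdot\Phi[(1-\Pi)A_y(s)w].$$
By (2.7), convolution by the indicator of $S_R$ has norm $\lesssim e^{(q+\varepsilon/4)R}$. Apply this to the scalar function $\gamma\mapsto\|\Phi(\gamma)\|$. Proposition 4.1(1) and Lemma 5.4 give
$$\|L_1(s)\|\lesssim e^{(q+1)R}\,e^{-(Q+1+\varepsilon/2)R}\,e^{(q+\varepsilon/4)R}=e^{-\varepsilon R/4}.$$
Fix $R$ so large that $\|L_1(s)\|\le1/2$ on $\Omega$.

The space $\mathcal W_0=\Pi\mathcal W$ is finite-dimensional. Hence
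$$\mathcal H=\ell^2\big(\Gamma;\operatorname{Hom}(\mathcal W_0,V)\big)\oplus\ell^2(\Gamma)$$
is isomorphic to $\ell^2(\Gamma)^N$ for some finite $N$. For $(u,h)\in\mathcal H$, put
$$(L_0(s)u)[w]=\sum_{y\in S_R}y\cdot u[\Pi A_y(s)w],\qquad C_s[w]=\sum_{y\in S_R}c_y(s)F(A_y(s)w),$$
and define
$$\Phi=\Phi(s;u,h)=(1-L_1(s))^{-1}\big(L_0(s)u+C_s*h\big).\tag{6.1}$$
By (4.4) and (2.7), the map $h\mapsto C_s*h$ is bounded from $\ell^2(\Gamma)$ to $\mathcal Y$, uniformly on $\Omega$. It is holomorphic in $s$ by Cauchy's estimates. Thus (6.1) is a holomorphic family of bounded equivariant maps $\mathcal H\to\mathcal Y$.

Let $\mathcal S_s\subset\mathcal H$ be the set of $(u,h)$ for which $\Phi$ satisfies the following conditions:

- **(a)** $\Phi[w]=u[w]$ for all $w\in\mathcal W_0$;
- **(b)** $\Phi[M_{P_y^s}U_yw]-y\cdot\Phi[w]=(c_y(s)F(w))*h$ for all $y\in\Gamma$ and $w\in\mathcal W$;
- **(c)** $\Phi[w]=(J_sF(w))*h$ for all $w$ such that $F(w)$ is smooth.

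By (4.1), (4.4) and (2.7), each single equation here defines the kernel of a holomorphic family of bounded equivariant operators $\mathcal H\to\ell^2(\Gamma;V)$ on $\Omega$. So Lemma 6.1 applies to $\mathcal S_s$.

**Step 2. If $\operatorname{Re}s>1$, then $\dim_\Gamma\mathcal S_s\ge1$.** For any $h\in\ell^2(\Gamma)$, define
$$\Phi^h[w]=(J_sF(w))*h.$$
By (4.2) and (2.7), $\Phi^h\in\mathcal Y$. Let $u$ be its restriction to $\mathcal W_0$. Equation (5.2) and the definition of $c_y(s)$ give
$$\Phi^h[w]=\sum_{y\in S_R}y\cdot\Phi^h[A_y(s)w]+C_s[w]*h.$$
That is, $\Phi^h=L_1(s)\Phi^h+L_0(s)u+C_s*h$. Hence $\Phi^h=\Phi(s;u,h)$.

Conditions (a) and (c) hold by definition, and (b) follows from (5.1). Thus $\mathcal S_s$ projects onto $\ell^2(\Gamma)$, which proves the claim. Lemma 6.1 now gives
$$\dim_\Gamma\mathcal S_0\ge1.\tag{6.2}$$

**Step 3. We have $\dim_\Gamma\mathcal S_0<1$.** Let $(u,h)\in\mathcal S_0$ and let $\Phi=\Phi(0;u,h)$. Since $c_y(0)=0$ and $M_1$ is the identity, (b) says that $\Phi[U_yw]=y\cdot\Phi[w]$. Put $u_0=\Phi[(\delta_e,0)]\in\ell^2(\Gamma;V)$. Then $\Phi[(\delta_y,0)]=y\cdot u_0$ for every $y$.

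Stationarity of $\nu$ means that $F(D,0)=\pi(D)\rho=0$. So (c) gives
$$0=\Phi[(D,0)]=u_0-\sum_y\mu(y)\,y\cdot u_0.$$
By Lemma 4.2, $u_0=0$. Finitely supported functions are dense in $\mathcal A$, so $\Phi$ vanishes on $\mathcal A\oplus0$.

Let $Z$ be a smooth 1-form. Lemma 5.3 gives $a\in\mathcal A$ with $F(a,Z)=0$. By (c),
$$\Phi[(0,Z)]=\Phi[(a,Z)]=0.$$
Smooth forms are dense in $\mathcal Z$, so $\Phi=0$. By (a), $u=0$.

Finally, let $f$ be the complex conjugate of a nonzero coordinate of $T$. Then $f$ is smooth and $Jf(e)\ne0$. By Lemma 5.3, $f=F(w)$ for some $w\in\mathcal W$, so (c) gives $Jf*h=0$. We have shown that
$$\mathcal S_0\subset0\oplus\{h\in\ell^2(\Gamma):\ Jf*h=0\}.$$
The second summand is closed and invariant, and it does not contain $\delta_e$. Its dimension is therefore less than $1$.

This contradicts (6.2). Together with Section 3, it proves Theorem 1.1. ∎
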